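# Beating Greedy in Online Matroid Intersection

Claude

*Autonomous unpublished manuscript*

## Abstract

In online matroid intersection, the ground set of a matroid arrives in parts, in adversarial order. We must irrevocably select at most one element from each part while keeping the selection independent. The fractional problem has competitive ratio $1-1/e$, but the best known integral ratio for general matroids was greedy's $1/2$.

We give a randomized integral algorithm with ratio $0.588$ for every matroid. It makes a constant number of independence queries per element. When $b$ elements may be selected from each part, its ratio tends to the optimal $1-1/e$ as $b\to\infty$.

We also beat greedy under any number of matroid constraints, answering a question of Borst, Kashaev and Koh on online hypergraph matching. Finally, we prove a ratio of $0.673$ for matching with laminar group fairness constraints in random order, answering a question of Sankar, Louis, Nasre and Nimbhorkar.

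## 1. Introduction

A matroid $M$ has ground set $E=P_1\sqcup\dots\sqcup P_n$. At time $j$ the part $P_j$ is revealed, and the algorithm irrevocably selects at most $b$ of its elements. Unless stated otherwise, $b=1$. The selected set must remain independent, and the algorithm has an independence oracle for revealed elements only.

The instance and its order are fixed in advance by an adversary. Let ALG be the number of selected elements and OPT the offline optimum. An algorithm is *$\rho$-competitive* if $\mathbb E[\mathrm{ALG}]\ge\rho\,\mathrm{OPT}$ on every instance.

Online bipartite matching is the case of a partition matroid. Sankar et al. [1] study *classified maximum matching* (CMM), in which items are assigned to platforms subject to quotas on classes of items. Each laminar family of quotas defines a matroid. General matroids also express constraints that couple several options of one item, such as regional caps shared by several platforms.

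### Previous results

**One matroid.** Greedy is $1/2$-competitive. For bipartite matching the optimal ratio is $1-1/e$ [2].

Wang and Wong [3] obtained $1-1/e$ with a matroid on the offline side, either fractionally or in random order. Hathcock, Jin, Patton, Sarkar and Zlatin [4] obtained $1-1/e$ for a more general fractional problem. Their integral results require either small bids, which excludes matroid constraints on unit-size elements, or that $M$ be a direct sum with each part containing at most one element of each summand.

To my knowledge, no integral algorithm was known to beat $1/2$ for general matroids in adversarial order. For the related problem of online submodular welfare, no polynomial-time algorithm beats $1/2$ unless $\mathsf{NP}=\mathsf{RP}$ [5].

**Several matroids.** If each element is subject to at most $\Delta$ matroid constraints, greedy has ratio $1/(\Delta+1)$. This is the online guarantee of [1] for $\Delta$ laminar families.

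Online matching in $k$-uniform hypergraphs with vertex arrivals is a special case, with $\Delta=k-1$. There, Borst, Kashaev and Koh [6] prove an upper bound of $2/k$ and beat $1/k$ when online degrees are bounded. They ask whether any integral algorithm beats greedy on general 3-uniform hypergraphs.

**Random order.** Sankar et al. [1] prove $1-1/e$ for laminar CMM in random order and ask whether this barrier can be broken. For ordinary bipartite matching, ratios $0.696$ [7] and $0.698$ [8] are known.

### New results

**Theorem 1 (main result).** Let $L\ge b\ge1$ be integers. For every matroid, in adversarial order, there is a randomized integral algorithm that makes at most $L$ independence queries per element and has competitive ratio at least
$$
\rho(b,L)=1-\Big(1+\frac bL\Big)^{-1}\prod_{c=b}^{L-1}\Big(1+\frac{b}{c(c+1)}\Big)^{-1}.
$$
In particular, $\rho(1,2)=5/9$, $\rho(1,40)>0.588$, and
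$$
\lim_{L\to\infty}\rho(1,L)=1-\frac{\pi}{\cosh(\pi\sqrt3/2)}=0.5881\ldots
$$
For general $b$,
$$
\rho\big(b,b(b+1)\big)\ \ge\ 1-\Big(1+\frac1{b+1}\Big)^{-(b+1)}=1-\frac1e-O(1/b).
$$

The last bound is optimal as $b\to\infty$. Indeed, giving each offline vertex $b$ copies turns an algorithm for capacity $b$ into one for fractional bipartite matching, where $1-1/e$ is optimal [2, 13].

The ratio $0.588$ also holds for unequal capacities $b_j$: present part $j$ as $b_j$ parts made of parallel copies of its elements.

For the next theorem, let $M_1,M_2,\dots$ be matroids on subsets $E_1,E_2,\dots$ of $E$, with each element in at most $\Delta$ of the sets $E_i$. The selection $X$ must be *feasible*, meaning that $X\cap E_i$ is independent in $M_i$ for every $i$.

**Theorem 2.** For every $\Delta\ge1$, in adversarial order, there is a polynomial-time randomized integral algorithm with competitive ratio at least
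$$
\frac{1}{\Delta+1-\frac1{22\Delta}}.
$$

Taking one rank-one matroid per offline vertex shows that greedy is suboptimal on $k$-uniform hypergraphs for every $k$, with no degree bound. For $k=3$ the ratio is $44/131>1/3$.

For the last theorem, consider a simple bipartite graph of items and platforms in which every vertex has a matroid on its incident edges. Items arrive online, and the selected edges must be independent at every vertex. This includes the many-to-many laminar model of [1].

**Theorem 3.** If items arrive in uniformly random order, Ranking has competitive ratio at least $517/768>0.673$ in this model.

### Ideas and credit

The main algorithm simulates a sequence of relaxed problems. In stage $c$, a part may hold $c$ elements. To pass to the next stage, each full part drops a random element, and the other parts greedily use the freed space.

The key estimate, Lemma 5, is a version for dependent sampling of the sampling lemma of Guruganesh and Singla [9], whose matching precursor is due to Konrad, Magniez and Mathieu [10]. In [9], the gain over greedy relies on random arrival order. Here the dropped elements are spare ones, so the lemma can be applied repeatedly in adversarial order.

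Theorem 2 uses randomized choices among several candidates, as in online correlated selection [11] and the bounded-degree result of [6]. Theorem 3 extends the gain-sharing analysis of [14, 12] to matroids. Ranking with matroid platforms was analyzed in adversarial order in [4].

**Notation.** We write $r$ for rank, $\mathrm{cl}$ for closure, and $r(X\mid Y)=r(X\cup Y)-r(Y)$. We write $X+e$ for $X\cup\{e\}$ and $X-e$ for $X\setminus\{e\}$. Throughout, $O$ is a fixed optimal solution.

## 2. One matroid: proof of Theorem 1

### 2.1 The algorithm

Maintain sets $I^L,I^{L-1},\dots,I^b$, initially empty. The elements of each part are listed in an arbitrary fixed order.

When $P_j$ arrives, set $C=\emptyset$. For each stage $c=L,L-1,\dots,b$:

1. **Drop.** If $|C|=c+1$, delete a uniformly random element of $C$, using fresh randomness.
2. **Refill.** Scan $P_j$ in order for as long as $|C|<c$. Add the scanned element $e$ to $C$ if $e\notin\mathrm{cl}(I^c\cup C)$.
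3. **Record.** Put $C_j^c=C$ and add these elements to $I^c$.

Finally, select $C_j^b$.

Let $I_j^c$ be the value of $I^c$ after part $j$. Call part $j$ *$c$-full* if $|C_j^c|=c$. Note that stage $c$ never depends on stages with a smaller index.

**Lemma 4.** For all $j$ and $c$:

1. $I_j^c$ is independent.
2. If part $j$ is not $c$-full, then $P_j\subseteq\mathrm{cl}(I_j^c)$.
3. If $c<L$, then $I_j^c\subseteq\mathrm{cl}(I_j^{c+1})$.

*Proof.* Use induction on $j$ and, for fixed $j$, downward induction on $c$.

If $c=L$, then $C$ is empty before Refill. Otherwise it is a subset of $C_j^{c+1}$, so it is independent in $M/I_{j-1}^{c+1}$. By statement 3 for $j-1$, it is also independent in $M/I_{j-1}^{c}$. Refill preserves independence, which proves statement 1.

If part $j$ is not $c$-full, Refill scanned all of $P_j$. This proves statement 2.

If Refill adds an element at a stage $c<L$, then part $j$ is not $(c+1)$-full. By statement 2, the added element lies in $\mathrm{cl}(I_j^{c+1})$. This proves statement 3. ∎

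In particular, the selected set $I_n^b$ is a valid solution.

### 2.2 A sampling lemma

Let $W$ be an independent set. Let $Q_1,\dots,Q_m$ be ordered lists of elements, with integer quotas $q_i\ge0$.

For $R\subseteq W$, define the *run on $R$* as follows. Start with $G=\emptyset$ and process the lists in turn. Examine the elements of $Q_i$ in order, accepting $e$ into $G$ if $e\notin\mathrm{cl}(R\cup G)$. Leave the list as soon as $q_i$ of its elements have been accepted or it is exhausted.

Let $G(R)$ be the set of accepted elements and $T(R)$ the set of examined elements.

**Lemma 5.** Let $B_1,\dots,B_s\subseteq W$ be disjoint blocks of size $c+1$. Obtain $R$ from $W$ by deleting one uniformly random element from each block, independently. Then
$$
\mathbb E\,r(T(R))\le(c+1)\,\mathbb E|G(R)|+|W|-(c+1)s .
$$

*Proof.* For any $R\subseteq W$, the sets $R$ and $G(R)$ are disjoint and their union is independent. Put
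$$
\sigma(R)=\mathrm{cl}(R\cup G(R))=\mathrm{cl}(R\cup T(R)).
$$
We first establish four deterministic facts.

**(a) If $R'\subseteq R$, then $\sigma(R')\subseteq\sigma(R)$.**

Suppose the two runs have spanned flats $F'\subseteq F$ just before list $i$. The run on $R$ examines the shortest prefix $Q$ of the list with $r(Q\mid F)=q_i$, or the whole list if there is no such prefix. Since $r(Q\mid F')\ge r(Q\mid F)$ for every $Q$, the run on $R'$ examines a prefix that is no longer. The inclusion of flats therefore persists after list $i$.

**(b) If $w\in W\setminus\sigma(R)$, the runs on $R$ and $R+w$ are identical.**

The set $(R\cup G(R))+w$ is independent. So, step by step, each accepted element is still accepted and each rejected element is still rejected.

Call $w\in W$ *critical for $R$* if $w\in\sigma(R-w)$. This definition applies whether or not $w\in R$. Let $K(R)$ be the set of critical elements.

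**(c) $|K(R)\setminus R|\le|G(R)|$.**

The set $R\cup K(R)\subseteq W$ is independent. It lies in $\sigma(R)$, which has rank $|R|+|G(R)|$.

**(d) $r(T(R))\le|K(R)\cap R|+|G(R)|$.**

Suppose $w\in R$ is not critical. By (b), the runs on $R-w$ and $R$ are identical, so
$$
T(R)\subseteq\mathrm{cl}\big((R\cup G(R))-w\big).
$$
For subsets $A,A'$ of an independent set, $\mathrm{cl}(A)\cap\mathrm{cl}(A')=\mathrm{cl}(A\cap A')$. Intersecting over all noncritical $w\in R$ shows that $(K(R)\cap R)\cup G(R)$ spans $T(R)$.

Now let $R$ be random. Fix an element $w$ of a block, and condition on the deletions in all other blocks. Let $R_0$ be $W$ with only those deletions made. Then $R-w\subseteq R_0-w$, with equality if $w$ is deleted.

If $w\notin\sigma(R_0-w)$, then by (a) it is never critical. Otherwise it is critical whenever it is deleted, which happens with probability $1/(c+1)$. In both cases,
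$$
\Pr[w\in K(R)\cap R]\le c\,\Pr[w\in K(R)\setminus R].
$$
Remove the conditioning and sum over all block elements. There are $|W|-(c+1)s$ other elements of $W$, so (c) gives
$$
\mathbb E|K(R)\cap R|\le c\,\mathbb E|G(R)|+|W|-(c+1)s .
$$
Combining this with (d) proves the lemma. ∎

### 2.3 The recurrence

Define $X_c=\frac bc\,\mathbb E|I_n^c|$, so that $X_b=\mathbb E[\mathrm{ALG}]$.

Let $U_c$ be the union of the parts that are not $c$-full. At most $|I_n^c|/c$ parts are $c$-full, and each contains at most $b$ elements of $O$. Hence
$$
\mathbb E\,r(U_c)\ge\mathrm{OPT}-X_c. \tag{1}
$$

By Lemma 4, $|I_n^L|\ge r(U_L)$. So $X_L\ge\frac bL(\mathrm{OPT}-X_L)$, or equivalently
$$
\Big(1+\frac bL\Big)(\mathrm{OPT}-X_L)\le\mathrm{OPT}. \tag{2}
$$

Now fix $b\le c<L$, and condition on all random choices in stages $c+1,\dots,L$. This fixes $W=I_n^{c+1}$. We apply Lemma 5 with the following data.

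- The blocks are the sets $C_j^{c+1}$ of the $(c+1)$-full parts.
- The lists are the other parts $P_j$, in arrival order, with quotas $c-|C_j^{c+1}|$.
- The set $R$ is $W$ after the drops of stage $c$. These drops are independent and uniform.

We claim that the refills of stage $c$ are exactly the run on $R$. The only difference is that, when testing $e\in P_j$, the run on $R$ also includes the set $R_{>j}$ of elements of $R$ from later parts.

By Lemma 4, both $e$ and the set against which the online algorithm tests it lie in $\mathrm{cl}(I_j^{c+1})$. Also, $R_{>j}$ is independent in $M/I_j^{c+1}$. Therefore
$$
r(Y\cup R_{>j})=r(Y)+|R_{>j}|\qquad\text{for every }Y\subseteq\mathrm{cl}(I_j^{c+1}).
$$
So the two tests agree, proving the claim.

It follows that $|I_n^c|=|W|-s+|G(R)|$. Moreover $U_c\subseteq T(R)$, because a part that is not $c$-full is scanned completely. Lemma 5, averaged over the conditioning, now gives
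$$
\mathbb E\,r(U_c)\le(c+1)\,\mathbb E|I_n^c|-c\,\mathbb E|I_n^{c+1}|=\frac{c(c+1)}b\,(X_c-X_{c+1}).
$$
Together with (1), this yields
$$
\Big(1+\frac b{c(c+1)}\Big)(\mathrm{OPT}-X_c)\le\mathrm{OPT}-X_{c+1}. \tag{3}
$$
Chaining (2) and (3) gives $X_b\ge\rho(b,L)\,\mathrm{OPT}$. Each stage tests each element at most once, which gives the query bound.

### 2.4 The constants

The numbers $b/L$ and $b/(c(c+1))$, for $b\le c<L$, sum to 1. When $L=b(b+1)$, each is at most $\delta=1/(b+1)$. Concavity gives $\ln(1+t)\ge(t/\delta)\ln(1+\delta)$ on $[0,\delta]$, and the bound for general $b$ follows.

For $b=1$, Euler's product for the gamma function and the reflection formula give
$$
\prod_{c\ge1}\frac{c^2+c+1}{c(c+1)}=\Big|\Gamma\Big(\frac32+\frac{i\sqrt3}2\Big)\Big|^{-2}=\frac{\cosh(\pi\sqrt3/2)}\pi=2.42818\ldots
$$
The factors with $c\ge L$ have product at most $e^{1/L}\le(1+1/L)\,e^{1/(2L^2)}$. Hence $1-\rho(1,L)\le0.41184\,e^{1/(2L^2)}$, which is below $0.412$ for $L=40$. This proves Theorem 1. ∎

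## 3. Several matroids: proof of Theorem 2

With several matroids, a refill could conflict with a later part, so the preceding argument does not apply. We instead reveal random choices only when needed and charge for each revelation.

By adding a free matroid, we may assume that every element lies in at least one $E_i$. Write $r_i(X)$ and $\mathrm{cl}_i(X)$ for the rank and closure of $X\cap E_i$ in $M_i$. A feasible set $X$ *blocks* $e\notin X$ if $X+e$ is infeasible.

### 3.1 The algorithm

Each part from which an element has been selected owns a *box*. This is a subset of the part containing the selected element, called the *key*. The union $W$ of all boxes is kept feasible, so the selection is feasible.

To *open* a box is to replace it by the singleton containing its key. Let $S$ be the union of the singleton boxes. When $P_j$ arrives:

1. Open every box of size at most $5\Delta$.
2. If $W$ blocks every element of $P_j$ but $S$ fails to block some $e\in P_j$, *probe* the first such $e$:
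   - For each $i$ such that $(W+e)\cap E_i$ contains a circuit, choose the first element of that unique circuit outside $S+e$. One exists because $S+e$ is feasible. Let $Q$ be the set of chosen elements, so $1\le|Q|\le\Delta$.
   - For each box $B$ meeting $Q$, open $B$ if its key is in $Q$. Otherwise replace $B$ by $B\setminus Q$.
   - Return to step 1.
3. Otherwise, greedily build $B\subseteq P_j$ with $W\cup B$ feasible, stopping when $|B|=10\Delta$ or $B$ is maximal. If $B\neq\emptyset$, make it a new box and select a uniformly random element as its key.

Every probe shrinks a box, so there are at most $10\Delta n$ probes. The algorithm uses the keys only through the resulting changes to the boxes. Hence, conditional on the history of the boxes, the keys are independent and uniform in their current boxes. The one-step expectations below are conditional on this history.

### 3.2 The potential

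Put
$$
\kappa=\frac1{22\Delta},\qquad\varepsilon=\frac{4\kappa}\Delta,\qquad\tau(s)=1-\varepsilon+\varepsilon\min\Big(1,\frac{5\Delta}s\Big).
$$
Give each element $w$ of a box of size $s$ the weight $\alpha_w=\tau(s)/s$. Elements outside $W$ have weight 0.

Elements of $S$ have weight 1, and every element of $W$ has weight at least
$$
\frac{\tau(10\Delta)}{10\Delta}=\frac{1-1/(11\Delta^2)}{10\Delta}\ge2\kappa. \tag{4}
$$

Let $T\subseteq O$ consist of the optimal elements whose parts have not finished being processed. With $Y_t=\{w:\alpha_w>t\}$, define
$$
\Phi(\alpha,T)=\sum_i\int_0^1\big(|Y_t\cap E_i|-r_i(Y_t\mid T)\big)\,dt .
$$
The $i$-th term equals $\sum_{w\in E_i}\alpha_w$ minus the maximum weight of an independent set in $M_i/(T\cap E_i)$. This gives the first of two properties.

**(P1)** $\Phi$ is nonnegative and concave in $\alpha$. If $\alpha'\ge\alpha$ coordinatewise, then
$$
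\Phi(\alpha',T)-\Phi(\alpha,T)\le\Delta\sum_w(\alpha'_w-\alpha_w).
$$

**(P2)** Removing an element $o$ from $T$ never increases $\Phi$. If $0<a\le1$ and $o\in\mathrm{cl}_i(\{w:\alpha_w\ge a\})$ for some $i$, the removal decreases $\Phi$ by at least $a$.

To prove (P2), note that $T$ is feasible. So for $o\in E_i$,
$$
r_i(Y\mid T-o)-r_i(Y\mid T)=1+r_i\big(Y\cup(T-o)\big)-r_i(Y\cup T).
$$
This is nonnegative, and it equals 1 if $o\in\mathrm{cl}_i(Y)$.

We track $\Psi=\Phi+|O\setminus T|$. It starts at 0 and is at least OPT at the end.

**Step 1.** Opening a box of size at most $5\Delta$ preserves every weight in expectation. By concavity, $\Psi$ does not increase in expectation.

**Step 2.** Consider a box of size $s$ containing $q\ge1$ elements of $Q$. Because of step 1, $s>5\Delta$.

After the probe, each of those $q$ elements has expected weight $1/s$. Each other element of the box has expected weight $\tau(s-q)/s$. Both values are at least the old weight $\tau(s)/s$. The expected total weight of the box is
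$$
\frac qs+\frac{s-q}s\,\tau(s-q)\le\frac qs+\frac{s-q}s(1-\varepsilon)+\frac{5\Delta\varepsilon}s=\tau(s)+\frac{\varepsilon q}s .
$$
The ratios $q/s$ sum to at most $1/5$ over all boxes. By Jensen's inequality and (P1), a probe increases $\Psi$ by at most $\Delta\varepsilon/5=4\kappa/5$ in expectation.

With probability at least $4/5$, no key lies in $Q$. Then all of $Q$ is removed and $e$ is no longer blocked, so the current part selects an element with no further probe. Therefore
$$
\tfrac45\,\mathbb E[\text{number of probes}]\le\mathbb E[\mathrm{ALG}].
$$
All probes together increase $\Psi$ by at most $\kappa\,\mathbb E[\mathrm{ALG}]$ in expectation.

**Step 3.** First add the new box, if any. Then remove the element $o\in O\cap P_j$, if any, from $T$. There are three cases.

- **$B=\emptyset$.** Then $S$ blocks all of $P_j$. By (P2) with $a=1$, $\Psi$ does not increase.
- **$|B|=10\Delta$.** By (P1) and (P2), the increase is at most $\Delta\tau(10\Delta)+1=\Delta+1-2\kappa$.
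- **$0<|B|<10\Delta$.** Adding the box costs at most $\Delta$. By maximality, $o$ lies in $B$ or is blocked by $W\cup B$. By (4) and (P2), removing it costs at most $1-2\kappa$.

So step 3 increases $\Psi$ by at most $\Delta+1-2\kappa$ per selected element. Adding the cost of the probes gives
$$
\mathrm{OPT}\le(\Delta+1-\kappa)\,\mathbb E[\mathrm{ALG}].
$$
This proves Theorem 2. ∎

## 4. Random order: proof of Theorem 3

Give each item $a$ an arrival time $x_a$ and each platform $p$ a rank $y_p$, all independent and uniform in $(0,1)$. When an item arrives, Ranking scans its edges by increasing platform rank. It accepts each edge that preserves independence at both endpoints.

Thus edges $ap$ are scanned in lexicographic order of $(x_a,y_p)$. A decision depends only on earlier edges at the same endpoints, so scanning in lexicographic order of $(y_p,x_a)$ gives the same result. The roles of the two sides are therefore symmetric.

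### 4.1 Reduction to two curves

Let $N$ and $M$ be the direct sums of the item matroids and the platform matroids, respectively. Let $\delta(p)$ be the set of edges at $p$.

**Lemma 6.** Run the scan with and without platform $p$, and let $S$ and $S'$ be the respective accepted sets. At every point,
$$
\mathrm{cl}_N(S')\subseteq\mathrm{cl}_N(S)\qquad\text{and}\qquad\mathrm{cl}_M(S)\subseteq\mathrm{cl}_M(S'\cup\delta(p)).
$$

*Proof.* Use induction along the scan. The run without $p$ accepts an edge exactly when it lies in neither $\mathrm{cl}_N(S')$ nor $\mathrm{cl}_M(S'\cup\delta(p))$. If the runs agree on an edge $f$, both inclusions persist.

If only the run without $p$ accepts $f$, then $f\notin\mathrm{cl}_M(S)$, so $f\in\mathrm{cl}_N(S)$. If only the run with $p$ accepts $f$, then $f\notin\mathrm{cl}_N(S')$, so $f\in\mathrm{cl}_M(S'\cup\delta(p))$. Again both inclusions persist. ∎

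Define $u(x,t)=(1+x-t)/2$ for $t<1$, and $u(x,1)=0$. This function is nonnegative and nonincreasing in $t$. Let each accepted edge $ap$ pay $u(x_a,y_p)$ to $a$ and $u(y_p,x_a)$ to $p$. The two payments sum to 1.

For $e=ap\in O$, let $\Theta_e$ be the least $t$ such that the accepted edges at $a$ with platform rank at most $t$ span $e$ in the matroid of $a$. Put $\Theta_e=1$ if there is no such $t$. Define $B_e$ symmetrically at $p$, using arrival times.

Fix $a$ and $t<1$. Since $O$ is independent at $a$, the number of its edges at $a$ with $\Theta_e\le t$ is at most the number of accepted edges at $a$ with platform rank at most $t$. So $a$ is paid at least the sum of $u(x_a,\Theta_e)$ over its optimal edges. The same holds for platforms. Hence
$$
\mathrm{ALG}\ge\sum_{e=ap\in O}Z_e,\qquad\text{where } Z_e=u(x_a,\Theta_e)+u(y_p,B_e). \tag{5}
$$

Fix $e=ap\in O$, and fix all times and ranks except $x=x_a$ and $y=y_p$. Let $\theta(x)$ be the value of $\Theta_e$ in the run without $p$. Let $\beta(y)$ be the value of $B_e$ in the run without $a$. These functions have three properties.

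1. **$\Theta_e\le\theta(x)$ and $B_e\le\beta(y)$.** This follows from Lemma 6 and symmetry.
2. **If $y<\theta(x)$ and $x<\beta(y)$, then $Z_e=1$.** Decisions at platforms of rank below $y$ do not depend on $p$. Decisions at items arriving before $x$ do not depend on $a$. So $e$ is accepted, giving $\Theta_e=y$ and $B_e=x$.
3. **Both functions are nondecreasing.** Call an edge at $a$ *available* if it is not spanned at its platform when $a$ arrives. The available set shrinks as $x$ increases. Since the graph is simple, the accepted edges at $a$ with platform rank at most $t$ form a basis, in the matroid of $a$, of the available edges with platform rank at most $t$. So $\theta$ is nondecreasing, and the argument for $\beta$ is symmetric.

Let $R=\{(x,y):y<\theta(x),\ x<\beta(y)\}$, and let $|R|$ denote its area. By properties 1 and 2, the conditional expectation of $Z_e$ is at least
$$
J=|R|+\iint_{[0,1]^2\setminus R}\big[u(x,\theta(x))+u(y,\beta(y))\big]\,dx\,dy .
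$$
By (5), the following lemma completes the proof.

### 4.2 The integral inequality

**Lemma 7.** For all nondecreasing $\theta,\beta:[0,1]\to[0,1]$, we have $J\ge517/768$.

*Proof.* We ignore sets of measure zero. Let $\ell(x)$ be the measure of $\{y:\beta(y)\le x\}$. Replacing $\theta$ by $\max(\theta,\ell)$ preserves $R$ and does not increase $J$, so assume $\theta\ge\ell$.

The square is then partitioned into $R$, $\{y>\theta(x)\}$ and $\{x>\beta(y)\}$. The column of $R$ at $x$ is an interval of some length $h(x)$ ending at $\theta(x)$. Its row at $y$ is an interval of some length $k(y)$ ending at $\beta(y)$. Comparing areas gives
$$
\int h=\int k=|R|,\qquad\int\theta+\int\beta=1+|R| .
$$

Put $f(x,y)=1-\frac{\theta(x)-y}2-\frac{\beta(y)-x}2$. Then
$$
\iint_{[0,1]^2}f=1-\frac{|R|}2,\qquad\iint_Rf=|R|-\frac14\int h^2-\frac14\int k^2 .
$$

Let $x_0$ and $y_0$ be the measures of $\{\theta<1\}$ and $\{\beta<1\}$. The integrand in $J$ equals $f$, minus $x/2$ when $x>x_0$, minus $y/2$ when $y>y_0$. Therefore $1-J=\Lambda_1+\Lambda_2$, where
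$$
\Lambda_1=\int_0^1\frac{h(1-h)}4\,dx+\int_{x_0}^1\frac{x(1-h)}2\,dx
$$
and $\Lambda_2$ is the symmetric expression in $k$ and $y_0$.

For $x<x_0$, use $h(1-h)/4\le1/16$. For $x_0<x<1$, we have $1-h(x)=\ell(x)\le y_0$. The concave quadratic
$$
\phi_x(q)=\frac{q(1-q)}4+\frac{xq}2
$$
has its maximum at $q=x+\frac12$. Writing $z_+=\max(z,0)$, for every $q\le y_0$ it satisfies
$$
\phi_x(q)\le\phi_x(y_0)+\tfrac14\big(y_0-x-\tfrac12\big)_+^2 .
$$
Integrating gives
$$
\Lambda_1\le\frac{x_0}{16}+\frac{(1-x_0)y_0(1-y_0)}4+\frac{y_0(1-x_0^2)}4+\frac{(y_0-x_0-\frac12)_+^3}{12}.
$$

Add the symmetric bound for $\Lambda_2$. At most one of the two cubic terms is nonzero, and it is at most $1/96$. With $z=x_0+y_0$, the other terms sum to $z/16+z(2-z)/4$, which is at most $81/256$. Hence
$$
J\ge1-\frac{81}{256}-\frac1{96}=\frac{517}{768}.
$$
This proves Lemma 7 and Theorem 3. ∎

## 5. What remains open

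For $b=1$, Theorem 1 places the optimal ratio between $0.588$ and $1-1/e\approx0.632$, but does not determine it. Theorem 2 shows that greedy is suboptimal, but its gain is small and a gap to the $2/k$ upper bound remains. The constant in Theorem 3 is below the $0.698$ known for ordinary bipartite matching.

## References

1. G. S. Sankar, A. Louis, M. Nasre, P. Nimbhorkar. Matchings with group fairness constraints: online and offline algorithms. IJCAI 2021. arXiv:2105.09522.
2. R. Karp, U. Vazirani, V. Vazirani. An optimal algorithm for on-line bipartite matching. STOC 1990.
3. Y. Wang, S. C. Wong. Matroid online bipartite matching and vertex cover. EC 2016.
4. D. Hathcock, B. Jin, K. Patton, S. Sarkar, M. Zlatin. The online submodular assignment problem. FOCS 2024. arXiv:2401.06981.
5. M. Kapralov, I. Post, J. Vondrák. Online submodular welfare maximization: greedy is optimal. SODA 2013.
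6. S. Borst, D. Kashaev, Z. K. Koh. Online matching on 3-uniform hypergraphs. arXiv:2402.13227.
7. M. Mahdian, Q. Yan. Online bipartite matching with random arrivals: an approach based on strongly factor-revealing LPs. STOC 2011.
8. B. Peng, Z. G. Tang. Harmonic Ranking for edge-weighted oblivious matching. arXiv:2608.12176.
9. G. Guruganesh, S. Singla. Online matroid intersection: beating half for random arrival. IPCO 2017. arXiv:1512.06271.
10. C. Konrad, F. Magniez, C. Mathieu. Maximum matching in semi-streaming with few passes. APPROX 2012.
11. M. Fahrbach, Z. Huang, R. Tao, M. Zadimoghaddam. Edge-weighted online bipartite matching. FOCS 2020.
12. Z. Huang, Z. G. Tang, X. Wu, Y. Zhang. Online vertex-weighted bipartite matching: beating $1-1/e$ with random arrivals. ACM Transactions on Algorithms, 2019.
13. B. Kalyanasundaram, K. Pruhs. An optimal deterministic algorithm for online $b$-matching. Theoretical Computer Science, 2000.
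14. N. Devanur, K. Jain, R. Kleinberg. Randomized primal-dual analysis of RANKING for online bipartite matching. SODA 2013.
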